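\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{clm*}{Claim}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Con}{\operatorname{Con}^\omega}

\begin{document}
\title{Asymptotic cones and Dehn functions of Lie groups and polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We decide, for every connected Lie group and every polycyclic group, whether its asymptotic cones are simply connected. Either all of them are, or all of them have fundamental group of cardinality continuum, and a graded nilpotent Lie algebra tells which. Besides the two obstructions known to cause an exponential Dehn function there is a third, an invariant symmetric form of weight zero. We prove that it forces the Dehn function to be at least cubic. Together with upper bounds of Cornulier and Tessera, this determines the Dehn function of every standard solvable real Lie group.
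\end{abstract}

\tableofcontents

\section{Introduction}

The fundamental groups of the asymptotic cones of a group reflect how hard it is to fill its loops. Gromov showed that if every cone is simply connected, then the Dehn function is polynomially bounded \cite[5.F]{Gr}. Papasoglu showed that a quadratic bound makes every cone simply connected \cite{Pap}. A polynomial bound does not suffice \cite{Br,OS}. Gromov also asked whether the fundamental group of a cone must be trivial or of cardinality continuum. Much of the evidence came from solvable groups: cones of nilpotent groups are contractible \cite{Pan}, while those of Sol contain Hawaiian earrings \cite{Bu}. This dichotomy fails in general \cite{OOS}, even among finitely generated solvable groups \cite{CT13}. Kent proved it for groups whose cones have cut-points and for many HNN extensions and amalgams \cite{Ke}. Following him, we call a group a \emph{prairie group} if all of its cones are simply connected.

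We determine the prairie groups among connected Lie groups and polycyclic groups. Cornulier attached to each such group a nilpotent Lie algebra $\fu=\bigoplus\fu_\alpha$ graded by real weights \cite{C08,C11}. For a real triangulable group it is the Lie algebra of the exponential radical. Cornulier and Tessera \cite{CT17}, building on work of Abels \cite{Ab}, isolated three conditions on $\fu$.
\begin{enumerate}
\item[(S)] \emph{The SOL obstruction.} Two weights of $\fu/[\fu,\fu]$ are negative multiples of each other.
\item[(H)] \emph{The homological obstruction.} The weight zero part of $H_2(\fu)$ is nonzero.
\item[(K)] \emph{The Killing obstruction.} There is a nonzero symmetric bilinear form $\kappa$ on $\fu$ such that $\kappa([x,y],z)=\kappa(x,[y,z])$, and $\kappa(\fu_\alpha,\fu_\beta)=0$ unless $\alpha+\beta=0$.
\end{enumerate}
In their notation (K) reads $\operatorname{Kill}(\fu)_0\ne0$. They proved that the Dehn function is exponential if (S) or (H) holds and polynomially bounded otherwise.

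\begin{thm*}[\ref{cones}]
Let $G$ be a connected Lie group or a polycyclic group. If none of \textup{(S), (H), (K)} holds, then every asymptotic cone of $G$ is simply connected. If one of them holds, then no asymptotic cone of $G$ is semilocally simply connected, and each has fundamental group of cardinality continuum.
\end{thm*}

Two of the obstructions have been treated before. Under (S), Velut recently showed that the fundamental group contains the Hawaiian earring group \cite{Ve}. Condition (H) is handled by central extensions, as in \cite{CT13,CT17}. We include short proofs of what we need in both cases. The main new case is (K), where we prove a sharp quantitative statement.

\begin{thm*}[\ref{cubic}]
The Dehn function of a connected Lie group or polycyclic group satisfying \textup{(K)} is at least cubic.
\end{thm*}

A real triangulable Lie group is \emph{standard solvable} if it has the form $U\rtimes\R^d$, where $U$ is its exponential radical. When such a group satisfies (K) but not (S) or (H), the results of \cite{CT17} place its Dehn function between $n^2$ and $n^3$. Our bound closes this gap, and shows that Papasoglu's theorem has a converse for these groups.

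\begin{cor*}[\ref{standard}]
The Dehn function of a standard solvable group is exponential if \textup{(S)} or \textup{(H)} holds, cubic if only \textup{(K)} holds, and at most quadratic otherwise. The group is a prairie group exactly in the last case.
\end{cor*}

\begin{cor*}[\ref{example}]
There is a polycyclic group of Hirsch length $10$ which has cubic Dehn function and no simply connected asymptotic cone.
\end{cor*}

The Lie algebra in this example goes back to Abels and is discussed in \cite{CT17}. The idea that (K) should obstruct simple connectivity of cones is due to Cornulier and Tessera, and we recall an announcement by them for this example. We know of no published proof, and of no earlier cubic lower bound.

Our proof does not exhibit a loop that is hard to fill. We consider a two-parameter family of loops of length $O(n)$. The form $\kappa$ gives a $2$-form on the parameter square, of total mass at least a constant times $e^{2n}$. If a loop is cut into $m$ triangles of size $r$, this $2$-form is a sum of contributions from the triangles. By B\'ezout's theorem, the loops that can be cut according to one planar pattern carry mass at most $e^{O(m+r)}$, and there are essentially $e^{O(m)}$ patterns. So some loop needs a number of triangles proportional to $n$, even when $r$ is a small multiple of $n$. Each such triangle costs area proportional to $n^2$.

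We do not compute the nontrivial fundamental groups, and outside the standard solvable case our result on Dehn functions is only a lower bound.

\subsection{Definitions}

Lie groups carry left-invariant Riemannian metrics, and $|x|=\dist(1,x)$. We write $\Con(X,d)$ for the asymptotic cone of $X$ with respect to a non-principal ultrafilter $\omega$ and a divergent scaling sequence $d=(d_i)$. A polycyclic group has a subgroup of finite index which is a cocompact lattice in a connected Lie group \cite[Theorem 4.28]{Ra}. Our conclusions are invariant under quasi-isometry, so we always replace a polycyclic group by such a Lie group.

A \emph{loop of length $\ell$} is a $1$-Lipschitz map $\gamma$ defined on $\R/\ell\Z$. We use a triangular version of the partitions of \cite{Pap,Ke}.

\begin{defn}
A \emph{partition of $\gamma$ of mesh $r$} consists of a simplicial triangulation $\Delta$ of a disc and a map $\Pi$ from its vertices to $X$ with the following properties.
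\begin{enumerate}[(i)]
\item Adjacent vertices have images at distance at most $r$.
\item If $v_1,\dots,v_q$ are the boundary vertices in cyclic order, then $\Pi(v_i)=\gamma(t_i)$ for parameters satisfying $0\le t_{i+1}-t_i\le r$, where $t_{q+1}=t_1+\ell$.
\end{enumerate}
Let $P(\gamma,r)$ be the least number of triangles in such a partition.
\end{defn}

For a connected Lie group $G$ and a fixed large $\rho$, the \emph{Dehn function} $\delta_G(\ell)$ is the supremum of $P(\gamma,\rho)$ over loops of length at most $\ell$. As usual, it is considered up to the equivalence generated by $f(n)\le Cg(Cn)+Cn$.

\begin{defn}
A \emph{model} is a semidirect product $U\rtimes N$ of simply connected nilpotent Lie groups with the following properties. The Lie algebra of $U$ decomposes as $\fu=\bigoplus\fu_\alpha$, where the \emph{weights} $\alpha$ are homomorphisms $N\to\R$ and $\Ad(h)$ is multiplication by $e^{\alpha(h)}$ on $\fu_\alpha$. Moreover, $0$ is not a weight of $\fu/[\fu,\fu]$.

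We put $A=N/[N,N]\cong\R^d$ and write $\bar h$ for the image of $h\in N$ in $A$. The action on $U$ factors through $A$. We fix a Euclidean norm on $\fu$.
\end{defn}

We rely on the following two results.

\begin{thm}[Cornulier \cite{C08,C11}]\label{model}
For every connected Lie group $G$ there are a model $G_1$, maps $\phi\colon G\to G_1$ and $\psi\colon G_1\to G$, and a constant $C$ such that
\[
\dist(\phi x,\phi y)\le C\dist(x,y)+C\log(2+|x|+|y|),\qquad \dist(\psi\phi x,x)\le C\log(2+|x|),
\]
and likewise with $\phi$ and $\psi$ exchanged. In particular, corresponding asymptotic cones of $G$ and $G_1$ are homeomorphic. If $G$ is triangulable, one can take $\fu$ to be the Lie algebra of its exponential radical, graded by the generalized weights of a Cartan subalgebra.
\end{thm}

We say that $G$ satisfies (S), (H) or (K) if the graded Lie algebra of its model does.

\begin{thm}[Cornulier and Tessera \cite{CT17}]\label{CT}
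Let $G$ be a standard solvable group. If \textup{(S)} or \textup{(H)} holds, then $\delta_G$ is exponential. If neither holds, then $\delta_G$ is at most cubic. If none of \textup{(S), (H), (K)} holds, then $\delta_G$ is at most quadratic.
\end{thm}

\section{Partitions of loops and asymptotic cones}

The first lemma says that multiplying the mesh by $k$ divides the number of triangles by about $k^2$. It is close in spirit to the subdivision lemma of \cite{Pap}, but it assumes no isoperimetric inequality.

\begin{lem}\label{coarsen}
There is an absolute constant $C$ such that, for every loop $\gamma$ of length $\ell$ in a metric space, every $\rho>0$ and every integer $k\ge2$,
\[
P(\gamma,11k\rho)\le C\Bigl(1+\frac{\ell}{k\rho}+\frac{P(\gamma,\rho)}{k^2}\Bigr).
\]
\end{lem}

\begin{proof}
Let $(\Delta,\Pi)$ be a partition of mesh $\rho$ with $t$ triangles, and hence at most $t+2$ vertices. The \emph{depth} of a vertex is its distance from $\partial\Delta$ in the $1$-skeleton. Choose a residue modulo $k$ so that the set $\Lambda$ of vertices of positive depth with that residue has at most $(t+2)/k$ elements. Call a component of the subgraph induced on $\Lambda$ \emph{large} if it has at least $k$ vertices, and \emph{small} otherwise. Depth is constant on each component. For a component $\sigma$, let $R(\sigma)$ be the set of vertices all of whose paths to $\partial\Delta$ meet $\sigma$. This set is connected, and only vertices of $\sigma$ have neighbours outside it.

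\begin{clm*}
If a shortest path from $v$ to $\partial\Delta$ meets $\sigma$, then $v\in R(\sigma)$.
\end{clm*}

Let $l$ be the depth of $\sigma$. We may assume that $v$ has depth greater than $l$. Let $\Omega$ be its component in the subgraph of vertices of depth greater than $l$. The complement of $\Omega$ is connected, since shortest paths from it to $\partial\Delta$ avoid $\Omega$. By planar duality, the edges leaving $\Omega$ can be arranged in a cycle in which consecutive edges lie in a common triangle. Their outer endpoints therefore form a connected set. This set has depth $l$ and meets $\sigma$, so it lies in $\sigma$. The claim follows.

Call a vertex \emph{hidden} if it lies in $R(\sigma)$ for some small $\sigma$, and \emph{visible} otherwise. Distinct components of $\Lambda$ are not adjacent. Hence two sets $R(\sigma)$ are either nested, or disjoint and not adjacent. A large component is entirely visible or entirely hidden, and $\partial\Delta$ is visible.

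We now choose \emph{seeds}. Cut $\partial\Delta$ into at most $1+\ell/(k\rho)$ blocks of consecutive vertices, with parameters in each block differing by at most $k\rho$. Each block is a seed, represented by its first vertex. In each visible large component, choose a maximal set of vertices at mutual distance greater than $2k$ in that component. Each of these vertices is also a seed. The $k$-balls about them in their components are disjoint and have at least $k$ vertices each. So the number $m$ of seeds satisfies
\[
m\le 1+\ell/(k\rho)+(t+2)/k^2 .
\]

A shortest path from a visible vertex to $\partial\Delta$ meets $\Lambda\cup\partial\Delta$ within $k$ steps. By the claim it does not meet a small component, and so it stays visible. Thus every visible vertex is joined to a seed by a visible path of length at most $3k$. Growing the seeds breadth first, we divide the visible vertices into $m$ connected classes, each within distance $3k$ of its seed. Add each maximal set $R(\sigma)$, with $\sigma$ small, to the class of one of its outside neighbours. The classes remain connected.

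Let $\Pi'$ send each class to the $\Pi$-image of the representative of its seed. Then $\Pi'$ and $\Pi$ differ by at most $4k\rho$ on visible vertices. They differ by at most $5k\rho$ on hidden vertices that have a neighbour in another class. Hence adjacent vertices have $\Pi'$-images at distance at most $11k\rho$.

Let $t'$ be the number of triangles meeting three different classes. Contract each class to a point and join the centre of each such triangle to its three classes. This gives a simple planar bipartite graph with $m+t'$ vertices and $3t'$ edges, so $t'\le2m$. All other triangles degenerate under the contraction. By van Kampen's lemma, the polygon formed by the boundary seeds bounds a planar diagram made of at most $t'$ triangles, whose edges join adjacent classes. Add a collar and subdivide barycentrically twice, giving each new vertex the image of a vertex of the cell containing it. The result is a partition of $\gamma$ of mesh $11k\rho$ with $O(m)$ triangles.
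\end{proof}

The next lemma adapts an argument of Conner and Kent \cite{CK}.

\begin{lem}\label{wild}
Let $G$ be a connected Lie group and $L>\epsilon>0$. Suppose that for all large $n$ there is a loop $\gamma_n$ based at $1$, of length at most $Ln$, and that $P(\gamma_n,\epsilon n)\to\infty$. Then no asymptotic cone of $G$ is semilocally simply connected, and each has fundamental group of cardinality continuum.
\end{lem}

\begin{proof}
Let $o$ be the base point of $\Con(G,d)$. For $\lambda>0$, the loops $\gamma_{\lceil\lambda d_i\rceil}$, linearly reparameterized, have an ultralimit $\gamma^\lambda$. It is based at $o$ and has length at most $L\lambda$.

We claim that $\gamma^\lambda$ is not homotopic to a loop in the ball $B(o,\epsilon\lambda/4)$. Otherwise, triangulate the homotopy annulus finely and cone off its inner boundary with a vertex sent to $o$. This gives a partition of $\gamma^\lambda$ of mesh $\epsilon\lambda/2$. Choosing representatives for the interior vertices bounds $P(\gamma_n,\epsilon n)$, for $n=\lceil\lambda d_i\rceil$, by a constant $\omega$-almost surely. This is a contradiction. In particular there are arbitrarily small essential loops.

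Choose $\lambda_j>0$ with $L\lambda_{j+1}<\epsilon\lambda_j/4$. For $J\subset\N$, let $\gamma_J$ be the concatenation of the loops $\gamma^{\lambda_j}$, $j\in J$, in order. If $J$ and $J'$ first differ at $j$, a homotopy from $\gamma_J$ to $\gamma_{J'}$ would make $\gamma^{\lambda_j}$ homotopic to a loop in $B(o,\epsilon\lambda_j/4)$. So the loops $\gamma_J$ are pairwise non-homotopic. Finally, the cone has at most continuum many points, and therefore at most continuum many loops.
\end{proof}

\section{Groups with the SOL or homological obstruction}

In this section and the next, $G=U\rtimes N$ is a model. The letters $C,c$ denote positive constants that may change from line to line. They depend only on $G$ and on choices made once and for all, and never on $n$, on the mesh, or on the number of triangles.

\subsection{Loops built from relations}

\begin{lem}\label{step}
If $r\ge1$ and $\dist(uh,u'h')\le r$, where $u,u'\in U$ and $h,h'\in N$, then
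\[
|\bar h'-\bar h|\le Cr\qquad\text{and}\qquad \bigl\|\Ad(h)^{-1}\log(u^{-1}u')\bigr\|\le e^{Cr}.
\]
\end{lem}

\begin{proof}
The element $(uh)^{-1}u'h'=(h^{-1}u^{-1}u'h)(h^{-1}h')$ is a product of at most $Cr$ elements of a fixed compact set. Move their $N$-components to the right. The $U$-component becomes a product of at most $Cr$ elements whose logarithms have norm at most $e^{Cr}$. The Baker--Campbell--Hausdorff formula gives the second estimate, and the first is clear.
\end{proof}

A \emph{word} is a sequence $w=(x_1,\dots,x_p)$ with $x_i\in\fu_{\alpha_i}$ and $\alpha_i\neq0$. Its \emph{value} is $\exp x_1\cdots\exp x_p$.

\begin{lem}\label{section}
There is a word $W(u)$ with value $u$, whose length and weights are fixed and whose entries are polynomial functions of $u\in U$.
\end{lem}

\begin{proof}
The Lie algebra $\fu$ is generated by vectors of nonzero weight. Let $\fu^k$ denote the terms of its lower central series. For each $k$, choose a basis of $\fu^k/\fu^{k+1}$ consisting of iterated brackets of $k$ such vectors. List all these brackets as $e_1,e_2,\dots$, in order of increasing $k$.

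If $e_j$ is the bracket of $y_1,\dots,y_k$, let $c_j(t)$ be the corresponding group commutator of $\exp(ty_1),\exp y_2,\dots,\exp y_k$. Then $\log c_j(t)\equiv te_j$ modulo $\fu^{k+1}$. Solving successively modulo $\fu^2,\fu^3,\dots$, we can write $u=\prod_jc_j(t_j(u))$ with polynomial functions $t_j$. Let $W(u)$ be obtained by writing out these commutators.
\end{proof}

For each nonzero weight $\alpha$, fix a one-parameter subgroup $h_\alpha$ of $N$ with $\alpha(h_\alpha(t))=t$. Let $w$ be a word whose entries have norm at most $e^T$, where $T\geq1$. Put $u_0=1$ and $u_i=u_{i-1}\exp x_i$. We define a path $\gamma_T(w)$ from $1$ to $u_p$. For $i=1,\dots,p$, it
\begin{enumerate}[(i)]
\item runs from $u_{i-1}$ to $u_{i-1}h_{\alpha_i}(T)$ along the one-parameter subgroup,
\item follows a geodesic, called a \emph{jump}, to $u_ih_{\alpha_i}(T)$, and
\item returns to $u_i$ along the one-parameter subgroup.
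\end{enumerate}
Since $h_{\alpha_i}(T)^{-1}\exp(x_i)h_{\alpha_i}(T)=\exp(e^{-T}x_i)$, the jumps have bounded length. So $\gamma_T(w)$ has length at most $CpT$. With Lemma \ref{section} this gives
\begin{equation}\label{distortion}
|u|\le C\log(2+\|\log u\|)\qquad(u\in U).
\end{equation}

Given vectors $x,y$ of nonzero weights and $s=(s_1,s_2)\in\R^2$, let $c(s)$ be the value of $(s_1x,s_2y,-s_1x,-s_2y)$, and put
\[
w(s)=\bigl(s_1x,\ s_2y,\ -s_1x,\ -s_2y,\ W(c(s)^{-1})\bigr).
\]
This word has value $1$, and its partial products $u_i(s)$ are polynomial in $s$. There is a constant $L\geq1$ such that its entries have norm at most $e^{Ln}$ whenever $|s_1|,|s_2|\le e^n$ and $n\ge1$. We obtain loops
\[
\gamma_n(s)=\gamma_{Ln}(w(s))
\]
of length at most $Cn$.

\begin{rmk}\label{adapted}
Let $\epsilon$ be small and $n$ large. In a partition of $\gamma_n(s)$ of mesh $\epsilon n$, slide the boundary vertices out of the jumps. The new partition has mesh $r=2\epsilon n$. Each boundary vertex $v$ now has image in a coset $u_{i(v)}(s)N$, with $i(v)$ taken modulo $p$. Consecutive jumps are separated by arcs of length at least $cn>r$. So the index $i(v)$ runs once through all its values, in order and with repetitions, as $v$ goes round the boundary. We call such a partition \emph{adapted}.
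\end{rmk}

\subsection{Exponentially many triangles}

The following arguments are coarse forms of the lower bounds in \cite{CT17}.

\begin{prop}\label{SH}
If \textup{(S)} or \textup{(H)} holds, then there is $\epsilon>0$ such that, for all large $n$, some loop $\gamma$ of length at most $Cn$ satisfies $P(\gamma,\epsilon n)\ge e^{n/2}$.
\end{prop}

\begin{proof}
Assume (S), with weights $\alpha$ and $\beta$. Choose linear forms $\ell_1,\ell_2$ on $\fu$ that vanish on $[\fu,\fu]$ and are supported on $\fu_\alpha$ and $\fu_\beta$ respectively. Choose them together with $x\in\fu_\alpha$ and $y\in\fu_\beta$ so that $\ell_1(x)=\ell_2(y)=1$. They define a homomorphism $\ell=(\ell_1,\ell_2)\colon U\to\R^2$.

Take $s=(e^n,e^n)$ and an adapted partition of $\gamma_n(s)$ with $m$ triangles. Send a vertex with image $uh$ to $\ell(u)$, and extend affinely. The boundary first goes round the square $[0,e^n]^2$. It then spells the commutators $c_j(t_j)$ of Lemma \ref{section}. Those with $k=1$ are trivial, because $c(s)\in[U,U]$. Each of the others gives a closed curve within bounded distance of one coordinate axis, since its unbounded entries are multiples of a single weight vector. So the boundary has winding number one about every point of $(C,e^n)^2$, and the triangles cover this square.

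For any $h$, one of $\alpha(h),\beta(h)$ is at most $0$. By Lemma \ref{step}, each triangle therefore has width at most $e^{Cr}$ in one coordinate direction. Comparing areas gives $me^{Cr}e^n\ge(e^n-C)^2$, which suffices when $\epsilon$ is small.

Now assume (H). Then $\fu$ has a non-split graded central extension $\tilde\fu$ by a line $\R z$ of weight zero. Since it does not split, $z\in[\tilde\fu,\tilde\fu]$. Thus $\tilde G=\tilde U\rtimes N$ is a model in which $\exp(\R z)$ is central. Give $G$ the quotient metric. By Lemma \ref{section}, there is a path $\tilde\gamma$ in $\tilde G$ of length at most $Cn$ from $1$ to $\exp(e^nz)$. It projects to a loop $\gamma$ in $G$.

Consider a partition of $\gamma$ of mesh $r=\epsilon n$ with $m$ triangles. For each edge $vv'$, lift $\Pi(v)^{-1}\Pi(v')$ to an element of $\tilde G$ of length at most $r$. On boundary edges use the increments of $\tilde\gamma$. The product round a triangle is some $\exp(tz)$, and $|t|\le e^{Cr}$ by Lemma \ref{step}. By centrality these numbers add up to $e^n$. Hence $m\ge e^{n-Cr}$.
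\end{proof}

\section{Groups with an invariant form of weight zero}

Fix a form $\kappa$ as in (K). It is invariant under $\Ad(U)$ and $\Ad(N)$. Its radical is a proper ideal, so it does not contain all the spaces $\fu_\alpha$ with $\alpha\ne0$. We can therefore fix $\alpha\neq0$, $x\in\fu_\alpha$ and $y\in\fu_{-\alpha}$ with $\kappa(x,y)=1$. We use these vectors to define $w(s)$ and $\gamma_n(s)$.

For $\fu$-valued $1$-forms $\theta,\eta$ on a manifold, define a real $2$-form by
\[
\langle\theta,\eta\rangle(\xi_1,\xi_2)=\kappa\bigl(\theta(\xi_1),\eta(\xi_2)\bigr)-\kappa\bigl(\theta(\xi_2),\eta(\xi_1)\bigr).
\]
Since $\kappa$ is symmetric, $\langle\theta,\eta\rangle=-\langle\eta,\theta\rangle$. For a smooth $U$-valued function $u$, put $\theta_u=du\,u^{-1}$. The form in the next lemma is familiar from the symplectic structure on spaces of flat connections \cite{Je,We}.

\begin{lem}\label{triangle}
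There are polynomials $Q_{ij}$ on $\fu\times\fu$ with the following property. Let $u,v,w$ be smooth $U$-valued functions, let $b\in A$ be constant, and put
\[
X=\Ad(b)^{-1}\log(u^{-1}v),\qquad Y=\Ad(b)^{-1}\log(u^{-1}w).
\]
Then, in fixed orthonormal coordinates on $\fu$,
\[
\langle\theta_u,\theta_v\rangle+\langle\theta_v,\theta_w\rangle+\langle\theta_w,\theta_u\rangle=\sum_{i,j}Q_{ij}(X,Y)\,dX_i\wedge dY_j .
\]
\end{lem}

\begin{proof}
By antisymmetry, the left side equals $\langle\theta_v-\theta_u,\theta_w-\theta_u\rangle$. We have
\[
\theta_v-\theta_u=\Ad(u)\,\theta_{u^{-1}v}=\Ad(u)\Ad(b)\,\theta_{\exp X},
\]
and similarly for $w$. As $\kappa$ is invariant, the left side equals $\langle\theta_{\exp X},\theta_{\exp Y}\rangle$. The Maurer--Cartan form of a nilpotent group has polynomial coefficients in exponential coordinates.
\end{proof}

The partial products of $w(s)$ define a $2$-form on the parameter plane,
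\[
\sigma=\sum_{i=1}^p\langle\theta_{u_{i-1}},\theta_{u_i}\rangle .
\]
Let $B=(-e^n,e^n)^2$.

\begin{lem}\label{mass}
$\int_B|\sigma|\ge c\,e^{2n}$.
\end{lem}

\begin{proof}
Write $\sigma=f(s)\,ds_1\wedge ds_2$, where $f$ is a polynomial. The function $u_4=c(s)$ is constant on both axes, so its differential vanishes at $0$. Every $u_i$ with $i\ge4$ is a smooth function of $u_4$. Hence, at $s=0$, the forms $\theta_{u_0},\theta_{u_1},\dots$ are
\[
0,\qquad x\,ds_1,\qquad x\,ds_1+y\,ds_2,\qquad y\,ds_2,\qquad 0,\ \dots,\ 0 .
\]
Thus $f(0)=2\kappa(x,y)=2$. By equivalence of norms on polynomials of bounded degree, the integral of $|f(e^ns)|$ over $(-1,1)^2$ is at least $c|f(0)|$.
\end{proof}

We come to the main estimate. The use of B\'ezout's theorem to bound the size of semialgebraic sets is standard; see \cite{YC}.

\begin{prop}\label{K}
If \textup{(K)} holds, then there is $\epsilon>0$ such that, for all large $n$, some $s\in B$ satisfies $P(\gamma_n(s),\epsilon n)\ge\epsilon n$.
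\end{prop}

\begin{proof}
Let $\epsilon$ be small and $r=2\epsilon n$. Suppose that, for every $s\in B$, the loop $\gamma_n(s)$ has an adapted partition of mesh $r$ with at most $m$ triangles. We will show that
\begin{equation}\label{goal}
c\,e^{2n}\le n^d\,e^{C(m+r)} .
\end{equation}
When $\epsilon$ is small enough and $n$ is large, this gives $m\ge n/C$, and the proposition follows from Remark \ref{adapted}.

In such a partition, write $\Pi(v)=u_vh_v$ and let $b_v$ be a point of $r\Z^d\subset A$ nearest to $\bar h_v$. The \emph{pattern} of the partition consists of the oriented triangulation $\Delta$, the indices $i(v)$ of its boundary vertices, and the points $b_v$ for all vertices. We consider patterns up to isomorphism.

\begin{clm*}
At most $n^de^{Cm}$ patterns occur.
\end{clm*}

By \cite{Tu}, there are at most $e^{Cm}$ triangulated discs with at most $m$ triangles and a marked boundary vertex. Mark a vertex of index $0$. The other indices are determined by the set of boundary edges along which the index increases, which leaves at most $2^{m+2}$ choices. The marked vertex lies on the loop, so for large $n$ there are at most $n^d$ choices for its point $b_v$. By Lemma \ref{step}, the difference $b_v-b_{v'}$ takes boundedly many values on edges $vv'$. A spanning tree now proves the claim.

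Fix a pattern $\tau$ that occurs. We treat the $U$-components of its vertices as variables. For a boundary vertex put $u_v=u_{i(v)}(s)$. For an interior vertex put $u_v=\exp z_v$, with $z_v\in\fu$ arbitrary. Together the $z_v$ form a vector $z\in\R^q$, where $q\le Cm$. For each oriented edge $vv'$ put
\[
X_{vv'}(s,z)=\Ad(b_v)^{-1}\log(u_v^{-1}u_{v'}),\qquad\text{and let}\qquad F(s,z)=\sum_{vv'}\|X_{vv'}(s,z)\|^2 .
\]
These functions are polynomials of degree at most a constant $D$, independent of $\tau$ and $n$. Every vertex is joined to the boundary by a path, so $F$ is proper on $\overline B\times\R^q$.

By Lemma \ref{step} and the bound $|b_v-\bar h_v|\le Cr$, a partition with pattern $\tau$ gives a point where $F\le R$, with $R=6me^{Cr}$. So $B$ is covered by the relatively closed sets
\[
B_\tau=\{s\in B : F(s,z)\le R\text{ for some }z\}.
\]

\begin{clm*}
$\int_{B_\tau}|\sigma|\le e^{C(m+r)}$.
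\end{clm*}

We first choose the vector $z$ algebraically. By Sard's theorem, the map $\nabla_zF\colon\R^{2+q}\to\R^q$ has a regular value $\xi$ so small that $|\xi\cdot z|<R/4$ on the compact set $\{s\in\overline B,\ F\le2R\}$. Then
\[
\Sigma=\{(s,z): s\in B,\ F(s,z)<2R,\ \nabla_zF(s,z)=\xi\}
\]
is a smooth surface. For $s\in B_\tau$, minimize $F(s,z)-\xi\cdot z$ over the compact set where $F(s,z)\le2R$. The minimum is less than $5R/4$, while the function exceeds $7R/4$ where $F=2R$. So the minimum is attained at a point of $\Sigma$. Thus the projection of $\Sigma$ contains $B_\tau$. Writing $\sigma$ also for its pullback, the area formula gives
\[
\int_{B_\tau}|\sigma|\le\int_\Sigma|\sigma| .
\]

Now sum the left side of Lemma \ref{triangle} over the oriented triangles of $\Delta$. The terms from interior edges cancel. A boundary edge contributes $0$ if the index is constant along it, and $\langle\theta_{u_{i-1}},\theta_{u_i}\rangle$ if the index increases from $i-1$ to $i$. The sum is therefore $\sigma$. Applying the lemma to each triangle $vv'v''$ with $b=b_v$, we get an identity of forms on $\R^{2+q}$:
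\begin{equation}\label{sum}
\sigma=\sum_{vv'v''}\ \sum_{i,j}Q_{ij}(X,Y)\,dX_i\wedge dY_j,\qquad X=X_{vv'},\quad Y=X_{vv''} .
\end{equation}

On $\Sigma$ we have $\|X\|,\|Y\|\le\sqrt{2R}$, so $|Q_{ij}(X,Y)|\le CR^C$. Consider the map $(X_i,Y_j)\colon\Sigma\to\R^2$. Its image lies in a square of area $8R$. The preimages of a regular value $(a_1,a_2)$ are nondegenerate solutions of
\[
\nabla_zF=\xi,\qquad X_i=a_1,\qquad Y_j=a_2 .
\]
These are $q+2$ equations of degree at most $D$ in $q+2$ unknowns. By B\'ezout's theorem they have at most $D^{q+2}$ nondegenerate solutions. Sard's theorem and the area formula give
\[
\int_\Sigma|dX_i\wedge dY_j|\le8R\,D^{q+2}.
\]
There are at most $Cm$ terms in \eqref{sum}. Hence $\int_\Sigma|\sigma|\le CmR^CD^{Cm}\le e^{C(m+r)}$, which proves the claim.

Summing over all patterns and using Lemma \ref{mass} yields \eqref{goal}.
\end{proof}

\section{Connected Lie groups and polycyclic groups}

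To prove simple connectivity we first remove the commutator subgroup of $N$.

\begin{lem}\label{product}
Let $G=U\rtimes N$ be a model and $G_A=U\rtimes A$. Then $\Con(G,d)$ is homeomorphic to $\Con(G_A,d)\times\R^e$, where $e=\dim[N,N]$.
\end{lem}

\begin{proof}
The homomorphism $uh\mapsto(u\bar h,h)$ identifies $G$ with the fibre product of $G_A$ and $N$ over $A$. It is a quasi-isometric embedding into $G_A\times N$. Indeed, it is Lipschitz, and \eqref{distortion} for $G$ together with Lemma \ref{step} for $G_A$ gives
\[
|uh|\le|u|+|h|\le C\bigl(1+|u\bar h|_{G_A}+|h|_N\bigr).
\]
Suppose that points of $\Con(G_A,d)$ and $\Con(N,d)$ have the same image in $\Con(A,d)=A$. Multiplying representatives of the first on the right by elements of $A$ of length $o(d_i)$, we obtain representatives in the fibre product. So $\Con(G,d)$ is homeomorphic to the fibre product of the two cones over $A$.

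By Pansu's theorem \cite{Pan}, dilated exponential coordinates identify $\Con(N,d)$ homeomorphically with $A\times\R^e$. The map to $A$ becomes the first projection, and the lemma follows.
\end{proof}

\begin{thm}\label{cones}
Let $G$ be a connected Lie group or a polycyclic group. If none of \textup{(S), (H), (K)} holds, then every asymptotic cone of $G$ is simply connected. If one of them holds, then no asymptotic cone of $G$ is semilocally simply connected, and each has fundamental group of cardinality continuum.
\end{thm}

\begin{proof}
By Theorem \ref{model} we may assume that $G$ is a model. If one of the conditions holds, apply Lemma \ref{wild} to the loops given by Proposition \ref{SH} or Proposition \ref{K}.

If none holds, then $G_A$ is a standard solvable group with the same graded Lie algebra $\fu$. Its Dehn function is at most quadratic by Theorem \ref{CT}, so its cones are simply connected by \cite{Pap}. Lemma \ref{product} completes the proof.
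\end{proof}

\begin{thm}\label{cubic}
The Dehn function of a connected Lie group or polycyclic group satisfying \textup{(K)} is at least cubic.
\end{thm}

\begin{proof}
Let $G_1,\phi,\psi$ be as in Theorem \ref{model}. For large $n$, Proposition \ref{K} gives a loop $\gamma$ in $G_1$, of length at most $Cn$, with $P(\gamma,\epsilon n)\ge\epsilon n$. Let $\eta>0$ be a small constant, to be chosen below. The constants $C,K$ will not depend on $\eta$, and $n$ will be large in terms of $\eta$.

Cut $\gamma$ into arcs of length between $\eta n/2$ and $\eta n$, and join the $\psi$-images of their endpoints by geodesics. The logarithmic errors are smaller than $\eta n$. So for a suitable $K\geq1$ we obtain a loop $\gamma'$ in $G$, whose length is $K$ times that of $\gamma$, such that
\[
\dist\bigl(\phi\gamma'(Kt),\gamma(t)\bigr)\le C\eta n\qquad\text{for all }t .
\]
Lemma \ref{coarsen}, with $k=\lfloor\eta n/\rho\rfloor$, gives a partition of $\gamma'$ of mesh $11\eta n$ with
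\[
m\le C\bigl(\eta^{-1}+\eta^{-2}n^{-2}\delta_G(Cn)\bigr)
\]
triangles.

We claim that $m\ge\epsilon n$. Otherwise all vertices of this partition lie within $Cn^2$ of the identity, so the errors in applying $\phi$ to them are $O(\log n)$. Apply $\phi$ to the interior vertices, and replace each boundary vertex $\gamma'(Kt)$ by $\gamma(t)$. This gives a partition of $\gamma$ of mesh $C\eta n$ with $m$ triangles. If $\eta$ is chosen so that $C\eta\le\epsilon$, this contradicts the choice of $\gamma$.

Comparing the two bounds on $m$, we get $\delta_G(Cn)\ge c\,n^3$ for all large $n$.
\end{proof}

Theorems \ref{CT}, \ref{cones} and \ref{cubic} together give the following.

\begin{cor}\label{standard}
The Dehn function of a standard solvable group is exponential if \textup{(S)} or \textup{(H)} holds, cubic if only \textup{(K)} holds, and at most quadratic otherwise. The group is a prairie group exactly in the last case.
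\end{cor}

In the last case the Dehn function is linear if the group is hyperbolic and quadratic if it is not, by Gromov's gap theorem. It remains to see that the cubic case occurs among discrete groups.

\begin{cor}\label{example}
There is a polycyclic group of Hirsch length $10$ which has cubic Dehn function and no simply connected asymptotic cone.
\end{cor}

\begin{proof}
Let $A=\{(a_1,a_2,a_3)\in\R^3:a_1+a_2+a_3=0\}$, with coordinate functions $\alpha_1,\alpha_2,\alpha_3$. Let $\fu$ be the Lie algebra generated by $x_1,x_2,x_3$, of weights $\alpha_1,\alpha_2,\alpha_3$, subject to the vanishing of all brackets $[x_i,[x_i,x_j]]$ and of all brackets of degree $4$. It has dimension $8$, and $G=U\rtimes A$ is standard solvable.

No two of the $\alpha_i$ are proportional, so (S) fails. By Hopf's formula, every weight of $H_2(\fu)$ is the weight of a defining relator. A bracket has weight zero only if it involves the three generators equally often, and no defining relator does. So (H) fails. Define a symmetric form by $\kappa(x_i,[x_j,x_k])=\det(x_i,x_j,x_k)$, where the determinant is taken in the basis $x_1,x_2,x_3$, and let $\kappa$ vanish on pairs of total degree other than $3$. This form is invariant and has weight zero, so (K) holds.

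To construct a lattice, let $E$ be a totally real cubic field and identify $E\otimes\R$ with the span of the $x_i$. By Dirichlet's theorem, the totally positive units of $E$ act as a lattice $\Gamma\cong\Z^2$ in $A$. The algebra $\fu$ is the quotient of the free $3$-step nilpotent Lie algebra on $E\otimes\R$ by the sum of the nonzero weight spaces in degree $3$. That sum is spanned by the vectors $gv-v$, with $g\in\Gamma$ and $v$ of degree $3$, so it is rational. The Lie subring $\Lambda\subset\fu$ generated by the integers of $E$ is therefore a $\Gamma$-invariant lattice in $\fu$. By the Baker--Campbell--Hausdorff formula, $\exp(12\Lambda)$ is a subgroup of $U$. Thus $\exp(12\Lambda)\rtimes\Gamma$ is a polycyclic cocompact lattice in $G$, and Theorem \ref{cones} and Corollary \ref{standard} apply.
\end{proof}

\end{document}
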